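\documentclass[11pt]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\allowdisplaybreaks[1]
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\bn}{\mathbf n}
\newcommand{\bg}{\mathbf g}
\newcommand{\bV}{\mathbf V}
\newcommand{\bW}{\mathbf W}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bT}{\mathbf T}
\newcommand{\bA}{\mathbf A}
\newcommand{\bxi}{\boldsymbol\xi}
\newcommand{\tu}{\tilde{\mathbf u}}
\newcommand{\EE}{\mathbb E}
\newcommand{\FF}{\mathbb F}
\newcommand{\GG}{\mathbb G}
\newcommand{\cE}{\mathcal E}
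\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\di}{div}

\begin{document}
\title{Sharp Interface Limit of a Navier--Stokes/Cahn--Hilliard System at and below the Critical Mobility}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the sharp interface limit of the Navier--Stokes/Cahn--Hilliard system in two and three dimensions for all mobilities with $m_\eps/\eps^3\to m_0\in[0,\infty)$. In this range the Young--Laplace law fails. For $m_0=0$ the interface becomes an elastic membrane, and in the plane the limit is Peskin's immersed boundary problem. For $m_0>0$ we obtain a new free boundary problem, in which the surface tension at each material point is determined by a one-dimensional Cahn--Hilliard equation driven by the stretching of the interface. We show that the limit problem is locally well-posed and that weak solutions with well-prepared data converge to its solution, with error $O(\eps^{1/2}+|m_\eps/\eps^3-m_0|)$, as long as this solution is regular and has a monotone profile. We prove the corresponding result for the Navier--Stokes/Allen--Cahn system as well.
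\end{abstract}

{\small\noindent
\textbf{Mathematics Subject Classification:} Primary: 76T99; Secondary: 35Q30, 35Q35, 35R35, 76D45, 74F10\\
\textbf{Key words:} Two-phase flow, sharp interface limit, Cahn--Hilliard equation, critical mobility, immersed boundary problem, relative energy}

\section{Introduction and Overview}

Let $\Omega\subset\R^d$, $d\in\{2,3\}$, be a bounded domain with smooth boundary and let $f(c)=\frac12(1-c^2)^2$. For an interface width $\eps>0$ and a mobility $m_\eps>0$ the Navier--Stokes/Cahn--Hilliard system, also called model H, reads
\begin{align}
\partial_t\bv^\eps+\bv^\eps\cdot\nabla\bv^\eps-\Delta\bv^\eps+\nabla p^\eps&=\mu^\eps\nabla c^\eps,\quad \di\bv^\eps=0&&\text{in }\Omega,\label{H1}\\
\partial_tc^\eps+\bv^\eps\cdot\nabla c^\eps&=m_\eps\Delta\mu^\eps&&\text{in }\Omega,\label{H2}\\
\mu^\eps&=-\eps\Delta c^\eps+\tfrac1\eps f'(c^\eps)&&\text{in }\Omega,\\
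\bv^\eps=0,\quad\partial_\bn c^\eps=\partial_\bn\mu^\eps&=0&&\text{on }\partial\Omega,\label{H4}
\end{align}
with initial values $(\bv_0^\eps,c_0^\eps)$. A transition layer relaxes to the optimal profile $\theta_0=\tanh$ in a time of order $\eps^3/m_\eps$, while the flow deforms it in a time of order one. Thus $m_\eps\sim\eps^3$ is the critical scaling. We show that, whenever $m_\eps/\eps^3\to m_0\in[0,\infty)$, the limit of \eqref{H1}--\eqref{H4} is
\begin{align}
\partial_t\bu+\bu\cdot\nabla\bu-\Delta\bu+\nabla p&=0,\quad\di\bu=0&&\text{in }\Omega^\pm(t),\label{L1}\\
[\bu]=0,\quad-[2D_s\bu-p\mathbf I]\bn&=\Sigma H\bn+\nabla_\Gamma\Sigma&&\text{on }\Gamma_t,\label{L2}\\
\partial_t\theta&=m_0J^2\partial_\rho^2\big(-J^2\partial_\rho^2\theta+f'(\theta)\big)&&\text{in }\R\times\Gamma_0,\label{L3}\\
\Sigma\circ X&=J\int_\R(\partial_\rho\theta)^2\dd\rho&&\text{on }\Gamma_0,\label{L4}\\
\bu|_{\partial\Omega}=0,\quad(\bu,\theta)|_{t=0}&=(\bu_0,\theta_0).\label{L5}
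\end{align}
Here $X(\cdot,t)$ is the flow of $\bu$, $\Omega^\pm(t)=X(\Omega^\pm(0),t)$, $\Gamma_t=X(\Gamma_0,t)$, and $J(s,t)$ is the area Jacobian of $X(\cdot,t)|_{\Gamma_0}$. The unit normal $\bn$ points into $\Omega^+(t)$, $H=-\di_\Gamma\bn$, $D_s$ is the symmetric gradient, and $[\cdot]$ is the trace from $\Omega^+(t)$ minus the trace from $\Omega^-(t)$.

The new unknown $\theta=\theta(\rho,s,t)$ is the profile carried by the material point $s\in\Gamma_0$. Formally $c^\eps\approx\theta(Jr/\eps,s,t)$, where $r$ is the signed distance to $\Gamma_t$: by incompressibility, a layer whose area grows by the factor $J$ becomes thinner by the same factor. The equilibrium surface tension is $\sigma:=\int_\R(\theta_0')^2\dd\rho=\frac43$.

The dependence of the limit on the mobility was studied by formal asymptotics in \cite{AGG}. The classical two-phase flow with tension $\sigma$ is associated with the range $\eps^3\ll m_\eps\ll1$, see also the computations in \cite{DSB}. For constant mobility, Abels and Marquardt \cite{AM1,AM2} proved convergence of a planar Stokes/Cahn--Hilliard system to a Stokes/Mullins--Sekerka system for short times. Abels and Lengeler \cite{AL} obtained varifold solutions in the limit for bounded $m_\eps\gg\eps$. For the Navier--Stokes/Allen--Cahn system, where the critical mobility is $\eps^2$, constant mobility is treated in \cite{HL,AFLM,LTo}. Abels, Fischer and Moser \cite{AFM} cover $m_\eps=\eps^\beta$ with $0<\beta<2$, and predict a different limit for $m_\eps\lesssim\eps^2$.

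Below the critical mobility, the known results concern non-convergence to the classical model. The Young--Laplace law fails for certain radial solutions with inflow \cite{AL}. For a \emph{prescribed} smooth velocity, Abels and Schaubeck \cite{AS} and Abels \cite{A} showed that the capillary stress acquires the factor $J$. That the gradient of a transported level set function records the stretching is also the basis of the numerical method of Cottet and Maitre \cite{CM}. To our knowledge the limit of the coupled system has not been determined for general data below the critical mobility, and no limit has been identified at the critical mobility.

We fix the following data. The set $\Omega^+(0)\subset\subset\Omega$ is a domain with smooth connected boundary $\Gamma_0$, $\Omega^-(0)=\Omega\setminus\overline{\Omega^+(0)}$, and $\bu_0\in C^\infty(\overline\Omega)^d$ is divergence free and vanishes on $\partial\Omega$. We write $\chi(\cdot,t)$ for the characteristic function of $\Omega^+(t)$ and
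\[
\mathcal F_\eps(c):=\int_\Omega\tfrac\eps2|\nabla c|^2+\tfrac1\eps f(c)\dd x.
\]
Regular solutions of the limit system and weak solutions of model H are defined in Section~\ref{sec:prel}. Regularity includes the monotonicity condition
\begin{equation}\label{mono}
\inf\,\partial_\rho\theta/\theta_0'>0.
\end{equation}

\begin{thm}[Main Result]\label{main}
Let $m_\eps/\eps^3\to m_0\in[0,\infty)$ and let \eqref{L1}--\eqref{L5} have a regular solution on $[0,T_0]$. Let $(\bv^\eps,c^\eps,\mu^\eps)$ be any weak solutions of \eqref{H1}--\eqref{H4} such that
\begin{equation}\label{data}
\|\bv_0^\eps-\bu_0\|_{L^2}^2+\|c_0^\eps-(2\chi(0)-1)\|_{L^1}\le C_0\eps,\qquad
\mathcal F_\eps(c_0^\eps)\le\sigma\mathcal H^{d-1}(\Gamma_0)+C_0\eps.
\end{equation}
Put $\delta_\eps:=\eps^{1/2}+|m_\eps/\eps^3-m_0|$. Then there are $C,\eps_0>0$ such that for all $\eps<\eps_0$, $t\in[0,T_0]$ and $\varphi\in C^1(\overline\Omega)^{d\times d}$
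\begin{align}
\|\bv^\eps(t)-\bu(t)\|_{L^2(\Omega)}+\|c^\eps(t)-(2\chi(t)-1)\|_{L^1(\Omega)}&\le C\delta_\eps,\label{conv1}\\
\Big|\int_\Omega\eps\nabla c^\eps\otimes\nabla c^\eps:\varphi\dd x-\int_{\Gamma_t}\Sigma\,\bn\otimes\bn:\varphi\dd\mathcal H^{d-1}\Big|&\le C\delta_\eps\|\varphi\|_{C^1}.\label{conv2}
\end{align}
\end{thm}

Condition \eqref{data} holds for $\bv_0^\eps=\bu_0$ and $c_0^\eps=\theta_0(r(\cdot,0)/\eps)$. By the next theorem the remaining hypothesis is always satisfied for some $T_0>0$.

\begin{thm}\label{wp}
For every $m_0\ge0$ there is $T_0>0$ such that \eqref{L1}--\eqref{L5} has a regular solution on $[0,T_0]$. Regular solutions are unique. If one exists on some interval $[0,T_0]$ for the parameter $m_0$, then one exists on the same interval for all nonnegative parameters near $m_0$. Its dependence on the parameter is locally Lipschitz in each of the norms of Definition~\ref{def:reg}.
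\end{thm}

\begin{thm}\label{AC}
Replace \eqref{H2} by the Allen--Cahn equation $\partial_tc^\eps+\bv^\eps\cdot\nabla c^\eps=-\frac{m_\eps}\eps\mu^\eps$, dropping the boundary condition for $\mu^\eps$, and replace \eqref{L3} by $\partial_t\theta=m_0(J^2\partial_\rho^2\theta-f'(\theta))$. Then Theorems~\ref{main} and~\ref{wp} hold with $m_\eps/\eps^2$ in place of $m_\eps/\eps^3$, and \eqref{mono} is automatic.
\end{thm}

\begin{rem}
\begin{enumerate}
\item If $m_0=0$, then $\theta\equiv\theta_0$, \eqref{mono} is trivial, and $\Sigma=\sigma J$. For $d=2$ and arclength $s$ on $\Gamma_0$, the surface force is $\sigma\partial_s^2X\dd s$. This is Peskin's problem for a Hookean string \cite{P}, whose well-posedness is studied in \cite{LT,MRS} for the Stokes and in \cite{TW} for the Navier--Stokes equations.
\item Since $f'(\theta_0)=\theta_0''$, expanding \eqref{L3} at $t=0$ gives
\[
J=1+t\di_{\Gamma}\bu_0+o(t),\qquad(\Sigma\circ X)/J=\sigma-2m_0t^2\|\theta_0'''\|_{L^2(\R)}^2\di_{\Gamma}\bu_0+o(t^2).
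\]
By \eqref{L2}, $\bu$ determines $\nabla_\Gamma\Sigma$. So if $\di_\Gamma\bu_0$ is not constant on $\Gamma_0$, different values of $m_0$ give different velocities, and none of them solves the classical problem.
\item For $m_0>0$ the fourth order equation \eqref{L3} has no maximum principle. We make no assertion beyond the first time at which \eqref{mono} fails.
\end{enumerate}
\end{rem}

The convergence proof uses the relative energy method of \cite{FLS,HL,AFM}. The functional in these works controls the failure of equipartition of energy, which here does not tend to zero. We use instead that every monotone profile is the optimal profile of some other double well potential. This potential depends on $(x,t)$, and \eqref{L3} is the condition under which the linear terms in the evolution of the associated relative energy cancel. A second difficulty is that $\nabla_\Gamma\Sigma$ forces $\nabla\bu$ to jump across $\Gamma_t$. Following the idea by which Fischer and Hensel \cite{FH} treat different viscosities, we shift this jump to a smoothed graph that approximates the diffuse interface.

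Section~\ref{sec:prel} contains the notions of solution and two auxiliary existence results. In Section~\ref{sec:constr} we construct the limit solution, the relative energy and the corrector of the velocity. The remainder terms are estimated in Section~\ref{sec:rem}, which ends with the proofs of Theorems~\ref{main} and~\ref{AC}.

\section{Preliminaries}\label{sec:prel}

We write $(\nabla\bu)_{ij}=\partial_ju_i$, $\|\cdot\|=\|\cdot\|_{L^2(\Omega)}$ and $D_t=\partial_t+\bu\cdot\nabla$. Integrals without a domain are over $\Omega$. The notation $A\simeq B$ means $C^{-1}B\le A\le CB$.

\subsection{Regular Solutions and Geometric Background}

Fix $q>d+2$ and let $B^\alpha:=B^\alpha_{qq}(\Gamma_0)$. On an interval $I=(t_1,t_2)$ define
\begin{align*}
\GG&=W_q^{1/2-1/(2q)}(I;L^q(\Gamma_0))\cap L^q(I;B^{1-1/q}),\\
\EE_1&=W^1_q(I;L^q(\Omega))\cap L^q(I;W^2_q(\Omega\setminus\Gamma_0)\cap W^1_{q,0}(\Omega)),\\
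\EE_2&=\{\pi\in L^q(I;W^1_q(\Omega\setminus\Gamma_0)):\textstyle\int\pi=0,\ [\pi]\in\GG\},\\
\EE_3&=W^1_q(I;B^{1-1/q})\cap L^q(I;B^{2-1/q}),\qquad
\EE_4=W^1_q(I;B^{-1/q})\cap L^q(I;B^{1-1/q}).
\end{align*}
Then $\EE_1\hookrightarrow C(\overline I;W^1_\infty(\Omega))$ and $\EE_4\hookrightarrow\GG$. Let $\cW^l$ be the space of $\vartheta\in C^l(\R)$ with finite norm $\max_{i\le l}\sup|\vartheta^{(i)}|/\theta_0'$.

Let $r_0$ be the signed distance to $\Gamma_0$, and $\zeta_0$ a cut-off function with small support and $\zeta_0(0)=1$. The vector fields $\zeta_0(r_0)(\partial_ir_0\,\partial_j-\partial_jr_0\,\partial_i)$ are divergence free, annihilate $r_0$, and span the tangent spaces of $\Gamma_0$. Their flows therefore preserve $\Omega^\pm(0)$, the volume, and the surface measure of $\Gamma_0$. We denote any one of these fields by $Y$ and any finite product of them by $Y^\alpha$.

\begin{defn}\label{def:reg}
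A solution of \eqref{L1}--\eqref{L5} with $\bu$ uniformly Lipschitz in space is \emph{regular} on $[0,T_0]$ if \eqref{mono} holds and if, with $\bV=\bu\circ X$ and $\pi=p\circ X$,
\[
Y^\alpha(\bV,\pi)\in\EE_1\times\EE_2,\qquad\theta-\theta_0\in C^1([0,T_0];C^l(\Gamma_0;\cW^l))\qquad\text{for all }\alpha,l.
\]
\end{defn}

For a regular solution $X\in C^1([0,T_0];C^l(\Gamma_0))$ for all $l$. Let $r(x,t)$ be the signed distance to $\Gamma_t$, positive in $\Omega^+(t)$. Choose $\delta\in(0,1)$ such that $4\delta$ is less than the injectivity radius of $\Gamma_0$ and
\[
x=X(s,t)+r\bn(X(s,t),t),\qquad|r|<4\delta,\quad s\in\Gamma_0,
\]
are coordinates on a subset of $\Omega$. There we put $\bn=\nabla r$. We have
\begin{equation}\label{geo1}
|D_tr|\le C|r|,\qquad|D_t\bn+(\nabla\bu)^T\bn+(\di_\Gamma\bu)|_{r=0}\,\bn|\le C|r|.
\end{equation}
The first bound holds because $\bu$ is Lipschitz and transports $\Gamma_t$. For the second, let $\mathbf P=\mathbf I-\bn\otimes\bn$. The functions $YX$ and $(\nabla\bu\circ X)YX=Y\bV$ are Lipschitz, so $\nabla\bu\,\mathbf P$ differs by $O(|r|)$ from its value at $r=0$. It remains to note that $(\nabla\bu)^T\bn=(\nabla\bu\,\mathbf P)^T\bn-\operatorname{tr}(\nabla\bu\,\mathbf P)\bn$, and that $D_t\bn=-(\nabla\bu\,\mathbf P)^T\bn$ on $\Gamma_t$.

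For a function $k$ on $\Omega$ we set
\[
\overline k(s):=\int_{-2\delta}^{2\delta}k(r,s)\dd r,\qquad k^*(s):=\sup_{|r|<2\delta}|k(r,s)|.
\]
The one-dimensional Sobolev embedding gives $\|k^*\|_{L^2(\Gamma_0)}\le C\|k\|_{H^1(\Omega)}$.

\subsection{Weak Solutions}

A \emph{weak solution} of \eqref{H1}--\eqref{H4} consists of
\[
\bv\in C_w([0,T_0];L^2_\sigma)\cap L^2(0,T_0;H_0^1),\quad c\in C_w([0,T_0];H^1)\cap L^2(0,T_0;H^2),\quad\mu\in L^2(0,T_0;H^1)
\]
which satisfy the equations in the usual weak sense and, for all $t$, the energy inequality
\begin{equation}\label{energy}
\tfrac12\|\bv(t)\|^2+\mathcal F_\eps(c(t))\le\mathcal A(t):=\tfrac12\|\bv_0^\eps\|^2+\mathcal F_\eps(c_0^\eps)-\int_0^t\|\nabla\bv\|^2+\mathcal D\dd t'.
\end{equation}
Here $\mathcal D:=m_\eps\|\nabla\mu\|^2$. Such solutions are obtained by Galerkin approximation, cf.\ \cite{B}. In the Allen--Cahn case only $\mu\in L^2(0,T_0;L^2)$ is required, and $\mathcal D:=\frac{m_\eps}\eps\|\mu\|^2$.

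For a function $k(c,x,t)$ we write $k'=\partial_ck$. The operators $\nabla_x$, $\di_x$, $\partial_t$ and $D_t$ are taken at fixed $c$, whereas $\nabla$ and $\di$ act on the composition with $c(x,t)$. Since $\partial_tc\in L^2(0,T_0;(H^1)')$, the chain rule
\begin{equation}\label{chain}
\frac{\mathrm d}{\mathrm dt}\int k=\int\partial_tk+\bv\cdot\nabla_xk-m_\eps\nabla\mu\cdot\nabla k'
\end{equation}
holds if $k$ is $C^1$ with bounded derivatives and $k'$ is Lipschitz in $(c,x)$.

\subsection{The Profile Equation}

Let $\mathcal O_T$ be the set of pairs $(m_0,j)\in[0,\infty)\times C([0,T];(0,\infty))$ for which \eqref{L3}, with $J=j(t)$ and initial value $\theta_0$, has a solution satisfying \eqref{mono} and $\theta-\theta_0\in C^1([0,T];\cW^l)$ for all $l$. On this set let $\cQ(j):=\int_\R(\partial_\rho\theta)^2\dd\rho$. Derivatives with respect to $m_0$ are one-sided at $0$.

\begin{lem}\label{profile}
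The set $\mathcal O_T$ is relatively open. It contains all $(m_0,j)$ with $\frac12\le j\le2$ if $T$ is small in terms of $m_0$. The solution is unique and depends smoothly on $(m_0,j)$ in the above spaces. Moreover, $\cQ'(j)$ extends to a bounded operator $L^q(0,T)\to W^1_q(0,T)$, which depends smoothly on $(m_0,j)$.
\end{lem}

\begin{proof}
The function $\vartheta=\theta-\theta_0$ has to solve
\[
\partial_t\vartheta+m_0j^4\partial_\rho^4\vartheta=m_0j^2\partial_\rho^2\big(f'(\theta_0+\vartheta)-f'(\theta_0)\big)+m_0(j^2-j^4)\theta_0''''.
\]
The propagator $P(t,t')$ of the left side is convolution with the biharmonic heat kernel at time $m_0\int_{t'}^tj^4$. This kernel and its derivatives decay faster than any exponential, and $\theta_0'(\rho-z)\le e^{2|z|}\theta_0'(\rho)$. Hence $P(t,t')$ is bounded on $\cW^l$, and $m_0\partial_\rho^2P(t,t')$ has norm at most $Cm_0^{1/2}(t-t')^{-1/2}$. The contraction principle gives a unique local solution with $\|\vartheta\|_{\cW^1}\le CT$, which implies \eqref{mono} for small $T$. The differentiated equations are linear in their highest order unknown, so Gronwall's lemma with singular kernel bounds all higher norms on the same interval.

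In the same way, if $b$ is bounded with all its $\rho$-derivatives, the solution of
\[
\partial_t\vartheta+m_0j^4\partial_\rho^4\vartheta=m_0j^2\partial_\rho^2(b\vartheta)+\mathsf f,\qquad\vartheta(0)=0,
\]
satisfies $\sup_t\|\vartheta\|_{\cW^l}\le C\|\mathsf f\|_{L^1(0,T;\cW^l)}$. Differences of solutions and derivatives of any order with respect to $(m_0,j)$ solve equations of this form. Their right sides contain finitely many $\rho$-derivatives of functions which are already controlled in every $\cW^l$. This yields openness and smoothness, the time derivatives being read off from the equations. A variation of $j$ enters $\mathsf f$ only as a scalar factor, so one such variation may be measured in $L^q(0,T)$.
\end{proof}

\subsection{A Linear Parabolic Problem with an Elastic Interface}

Let $\EE=\EE_1\times\dots\times\EE_4$ and
\[
\FF=L^q(I\times\Omega)\times\big(L^q(I;W_q^1(\Omega\setminus\Gamma_0))\cap W^1_q(I;\dot W_q^{-1})\big)\times\GG\times L^q(I;B^{1-1/q})\times L^q(I;B^{-1/q}),
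\]
where $\dot W_q^{-1}$ is the dual of $W^1_{q'}(\Omega)/\R$. A left subscript $0$ indicates that all existing time traces vanish at $t_1$. These subspaces carry the norms of the extensions by zero to $(-\infty,t_2)$, so that embedding constants do not depend on $\tau:=t_2-t_1$.

\begin{prop}\label{linear}
Let $\alpha_1,\alpha_2,\alpha_3\in C^\infty(\Gamma_0)$ be positive. For small $\tau$ and every $\mathsf f\in{}_0\FF$ the system
\begin{gather*}
\partial_t\bV-\Delta\bV+\nabla\pi=\mathsf f_1,\qquad\di\bV=\mathsf f_2,\qquad[2D_s\bV-\pi\mathbf I]\bn+\alpha_1\nabla_\Gamma j+\alpha_2k\bn=\mathsf f_3,\\
\partial_tj-\alpha_3\di_\Gamma\bV=\mathsf f_4,\qquad\partial_tk-\bn\cdot\Delta_\Gamma\bV=\mathsf f_5
\end{gather*}
has a unique solution $(\bV,\pi,j,k)\in{}_0\EE$. The solution operator is bounded independently of $\tau$.
\end{prop}

\begin{proof}
By \cite[Theorem~3.1]{KPW}, the first two equations together with
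\[
[2D_s\bV-\pi\mathbf I]\bn+(\Delta_\Gamma h)\bn=\mathsf f_3,\qquad\partial_th=\bV\cdot\bn
\]
and zero initial values have a unique solution, and $(\bV,\pi,\Delta_\Gamma h)$ is bounded in ${}_0\EE_1\times{}_0\EE_2\times{}_0\EE_4$ by the data. After subtracting $(\bV,\pi,0,\Delta_\Gamma h/\alpha_2)$ we may assume $\mathsf f_1=\mathsf f_2=\mathsf f_3=0$.

Let $\mathcal S\bT$ be the velocity of the stationary Stokes problem in $\Omega$ with no-slip condition and surface force $\bT$ on $\Gamma_0$. We use the following classical facts, see \cite{Ga,HW}. The operator $\mathcal S$ maps $B^{-1/q}$ into $W^1_{q,0}(\Omega)$ and $B^{1-1/q}$ into $W^2_q(\Omega\setminus\Gamma_0)$, and the pressure jump is $\bT\cdot\bn$. Its trace on $\Gamma_0$ is the single layer operator up to a smoothing operator. It is thus a classical pseudodifferential operator of order $-1$. Its principal symbol at a tangent vector $\mathbf k\neq0$ is
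\[
\frac1{2\pi}\int_\R\Big(\mathbf I-\frac{(\mathbf k+z\bn)\otimes(\mathbf k+z\bn)}{|\mathbf k|^2+z^2}\Big)\frac{\mathrm dz}{|\mathbf k|^2+z^2}
=\frac1{4|\mathbf k|}\Big(2\mathbf I-\frac{\mathbf k\otimes\mathbf k}{|\mathbf k|^2}-\bn\otimes\bn\Big).
\]

Given $(j,k)$, put $\bT=\alpha_1\nabla_\Gamma j+\alpha_2k\bn\in{}_0\EE_4$. By maximal regularity of the Stokes operator $A$ on $L^q_\sigma(\Omega)$, the first three equations have the unique solution
\[
\bV=\mathcal S\bT+\bV_1,\qquad\bV_1(t)=-\int_{t_1}^te^{-(t-t')A}\mathcal S\partial_t\bT(t')\dd t'.
\]
Since $D(A^{1/2})=W^1_{q,0}\cap L^q_\sigma$ by \cite{Gi}, Young's inequality gives
\[
\|\bV_1\|_{L^q(I;W^2_q)}\le C\tau^{1/2}\|\bT\|_{\EE_4}.
\]
For $y=(j,(1-\Delta_\Gamma)^{-1/2}k)\in({}_0\EE_3)^2$ the last two equations now take the form $\partial_ty+\mathcal By=\tilde{\mathsf f}+\mathcal Ky$ in $L^q(I;B^{1-1/q})^2$. Here $\|\mathcal K\|\le C\tau^{1/2}$, and $\mathcal B$ is a pseudodifferential operator of order one with principal symbol
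\[
\tfrac14|\mathbf k|\operatorname{diag}(\alpha_1\alpha_3,\alpha_2).
\]
As this symbol is positive, $-\mathcal B$ generates an analytic semigroup on $L^q(\Gamma_0)^2$ with domain $W^1_q(\Gamma_0)^2$, see \cite{ES}. By \cite{DG}, $\mathcal B$ has maximal $L^q$-regularity in the real interpolation space $(B^{1-1/q})^2$. A Neumann series finishes the proof.
\end{proof}

\section{Construction of the Limit Solution and the Comparison Fields}\label{sec:constr}

\subsection{Existence of Regular Solutions}

We use Lagrangian coordinates. For $d=3$ the interface does not resist shear, so only its area element and its mean curvature gain regularity. We therefore treat them as separate unknowns $j$ and $k$.

For $z=(\bV,\pi,j,k)\in\EE$ let $X=X_0+\int_0^t\bV$, where for the moment $X_0=\operatorname{id}$. Let $\bA=\operatorname{cof}\nabla X$ and $\nabla_\bA=\bA\nabla$, and form $\Delta_\bA$ and $D_{s,\bA}$ from $\nabla_\bA$. Let $\bn_X,J_X,H_X,\nabla_X$ be the normal, area Jacobian, mean curvature and surface gradient of $X|_{\Gamma_0}$. Define
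\[
\cN(z):=\begin{pmatrix}
\partial_t\bV-\Delta_\bA\bV+\nabla_\bA\pi\\
\di(\bA^T\bV)\\
[2D_{s,\bA}\bV-\pi\mathbf I]\bn_X+\nabla_X(j\cQ(j))+j\cQ(j)k\bn_X\\
\partial_t(j-J_X)\\
\partial_t(k-H_X)
\end{pmatrix},
\]
where $\cQ$ acts for each fixed $s\in\Gamma_0$. Let $z^0=(\bu_0,\pi_0,1,H_{\Gamma_0})$, constant in time, where $\pi_0$ is piecewise smooth with mean zero and $[\pi_0]=\sigma H_{\Gamma_0}$. Since $\di(\bA^T\bV)=\bA:\nabla\bV=\partial_t\det\nabla X$, the Lagrangian form of \eqref{L1}--\eqref{L5} is $\cN(z)=0$ with $z\in z^0+{}_0\EE$.

\begin{lem}\label{iso}
The map $\cN\colon z^0+{}_0\EE\to{}_0\FF$ is smooth in $(z,m_0)$ near any regular solution $z$, and $\cN'(z)$ is an isomorphism. The same holds at $z^0$ on short intervals. On short intervals the bounds for $\cN'(z)^{-1}$ and $\cN''$ do not depend on the length.
\end{lem}

\begin{proof}
The coefficients are smooth functions of $\nabla X$. They lie in the Banach algebra $W^1_q(I;W^1_q(\Omega\setminus\Gamma_0))$, and their traces lie in the algebra $\mathbb A:=W^1_q(I;B^{1-1/q})$. Functions in $C^{1/2}(\overline I;B^{1-1/q})\supset\mathbb A$ are multipliers on $\GG$. As $1-d/q>1/q$, they are also multipliers on $L^q(I;B^{-1/q})$. For the tension we write
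\[
\nabla_\Gamma(j\cQ(j))=\cQ(j)\nabla_\Gamma j+j\cQ'(j)\nabla_\Gamma j.
\]
By Fubini's theorem, $\mathbb A=W_q^{1-1/q}(\Gamma_0;W^1_q(I))$ and $\nabla_\Gamma j\in W_q^{1-1/q}(\Gamma_0;L^q(I))$. So Lemma~\ref{profile} shows that $j\mapsto\cQ(j)$ and $j\mapsto j\cQ'(j)\nabla_\Gamma j$ are smooth from $\EE_3$ to $\mathbb A$. This proves smoothness and the bound for $\cN''$.

Now restrict $\cN'(z)$ to variations $\dot z$ which vanish up to a time $t_1$, consider it on $(t_1,t_1+\tau)$, and freeze the coefficients at $t_1$. The map $X(t_1)$ is bi-Lipschitz, volume preserving, piecewise $W^2_q$, and smooth on $\Gamma_0$. It transforms the principal part into the operator of Proposition~\ref{linear} for the interface $\Gamma_{t_1}$, with $(\alpha_1,\alpha_2,\alpha_3)=(\Sigma/J,\Sigma,J)|_{t=t_1}$. The remaining terms are of two kinds.

Terms of the first kind contain a factor from one of the two algebras which vanishes at $t_1$. This factor is an increment of a coefficient, or $\nabla\dot X$, or $\dot j$, or a variation of one of the two $\mathbb A$-valued maps above. Its norm in $C^{1/2}$ with respect to time gains $\tau^{1/2-1/q}$. Terms of the second kind contain at most one derivative of $\dot\bV$, with a bounded coefficient, and need only be estimated in $L^q$. They occur in the time derivative of the variation of $\bA^T\bV$ and in the last component, and they gain $\tau^{1/q}$.

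Hence the restricted operator is invertible for small $\tau$, uniformly in $t_1$ by compactness. Since $\cN'(z)$ is causal, we can solve $\cN'(z)\dot z=\mathsf f$ uniquely in finitely many steps. For $z^0$ only the step $t_1=0$ is needed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{wp}]
The norm of $\cN(z^0)$ in ${}_0\FF$ tends to zero with the length of the interval. So Lemma~\ref{iso} and the contraction principle give a solution $z$ on a short interval, at which $\cN'(z)$ is invertible. Similarly, the implicit function theorem continues a regular solution on $[0,T_0]$ to nearby values of $m_0$. In both cases $X(t)$ is $W^1_\infty$-close to a bi-Lipschitz homeomorphism of $\overline\Omega$ and fixes $\partial\Omega$, hence it is such a homeomorphism itself.

For the tangential regularity we combine the parameter trick of \cite{An} with invariance under relabelling, cf.\ \cite{EM}. Let $\Phi_\gamma$, $\gamma\in\R^l$, be the composition of the flows of $l$ of the fields $Y$ at times $\gamma_1,\dots,\gamma_l$. It preserves volume and surface measure. Thus $z\circ\Phi_\gamma$ solves the same equations with $X_0=\Phi_\gamma$ and with $z^0\circ\Phi_\gamma$ in place of $z^0$. These data are smooth in $\gamma$, and $\gamma\mapsto z\circ\Phi_\gamma$ is continuous in $\EE$. By the implicit function theorem, including its uniqueness part, $z\circ\Phi_\gamma$ is smooth in $(\gamma,m_0)$. Differentiating at $\gamma=0$ shows that $Y^\alpha z\in\EE$, with smooth dependence on $m_0$. The assertions on $\theta$ follow from Lemma~\ref{profile}.

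Finally, suppose two regular solutions agree up to time $t_1$. By Lemma~\ref{iso} the norm $N_\tau$ of their difference on $(t_1,t_1+\tau)$ satisfies $N_\tau\le CN_\tau^2$. It tends to zero with $\tau$, so it vanishes for small $\tau$.
\end{proof}

\subsection{The Relative Energy}

From here until Section~\ref{sec:final} we assume that $m_\eps=m_0\eps^3$ exactly, with $m_0>0$, and we drop the superscript $\eps$. Constants depend only on $C_0$, $T_0$, the fixed data, $\delta$, an upper bound for $m_0$, the infimum in \eqref{mono}, and finitely many norms of the regular solution.

Let $g_0(c)=(1-c^2)_+$. We express the slope of the profile as a function of its value:
\begin{equation}\label{gdef}
g\big(\theta(\rho,s,t),X(s,t),t\big):=J(s,t)\,\partial_\rho\theta(\rho,s,t).
\end{equation}
Extend $g$ constantly in $r$ for $|r|\le2\delta$. Interpolate with a cut-off function of $r$ so that $g=g_0$ for $|r|\ge3\delta$, and put $g=0$ for $|c|\ge1$. Define
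\[
F:=\begin{cases}\frac12g^2,&|c|\le1,\\ f,&|c|\ge1,\end{cases}\qquad
M:=f'-F',\qquad N:=g(gM')',\qquad G:=\int_{-1}^cg\dd c'.
\]
Thus $F$ is the double well potential whose optimal profile is $\theta(J\,\cdot)$. By \eqref{L4} the function $G(1,x,t)$ extends $\Sigma$, and we denote it by $\Sigma$ too.

Let $\eta$ be smooth, even and supported in $(-\delta,\delta)$, with $0\le\eta\le1$ and $1-\eta(r)\simeq\min(r^2,1)$. Put $\bxi=\eta(r)\bn$ and $\bg=g\bxi$. Let $\mathcal C$ be the class of functions $k(c,x,t)$ which vanish for $|c|\ge1$ and satisfy $|(g_0\partial_c)^i\nabla_x^lk|\le C_{il}\,g_0$ for all $i,l$. Such functions and their $x$-derivatives are Lipschitz in $c\in\R$.

\begin{lem}\label{glem}
We have $g\simeq g_0$ and $g,\partial_tg,M,gM',N\in\mathcal C$. Moreover,
\begin{equation}\label{geq}
\big|D_t\bg+(\nabla\bu)^T\bg-m_0(gN'-g'N)\bxi\big|\le Cg|r|.
\end{equation}
\end{lem}

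\begin{proof}
Integrating $\partial_\rho\theta\simeq\theta_0'$ from $\pm\infty$ gives $1\mp\theta\simeq1\mp\theta_0$. Hence $g_0(\theta)\simeq\theta_0'\simeq g$. In the variables $(\rho,s,t)$ we have $g\partial_c=J\partial_\rho$, and a derivative $\partial$ in $s$ or $t$ at fixed $c$ becomes $\partial-(\partial\theta/\partial_\rho\theta)\partial_\rho$. The quotients $\partial\theta/\partial_\rho\theta$ and $g/g_0$ are bounded with all derivatives in $(\rho,s)$. So $g,\partial_tg\in\mathcal C$, and $\mathcal C$ is invariant under $g\partial_c$. This gives the assertions on $M$ and $N$.

On the interface $M=f'(\theta)-J^2\partial_\rho^2\theta$, so \eqref{L3} reads $\partial_t\theta=m_0N$. Differentiating \eqref{gdef} in time and using $\partial_tJ=J\di_\Gamma\bu$, we obtain
\[
D_tg+m_0g'N=g\di_\Gamma\bu+m_0gN'\qquad\text{on }\Gamma_t.
\]
Away from $\Gamma_t$ this holds up to $O(g|r|)$, and \eqref{geq} follows from \eqref{geo1}.
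\end{proof}

We now set
\[
\bZ:=\eps\nabla c-\bg,\qquad U:=F-\tfrac12|\bg|^2\ge0,\qquad e:=\tfrac1\eps\big(\tfrac12|\bZ|^2+U\big),\qquad E:=\int e,\qquad\omega:=\tfrac1\eps g^2.
\]
For $|c|\le1$ we have $U=\frac12g^2(1-\eta^2)\simeq g^2r^2$, and otherwise $U=f$. Together with \eqref{geo1} and \eqref{energy} this gives
\begin{equation}\label{Ubounds}
r^2\omega\le Ce,\qquad|D_tU|\le CU,\qquad|\nabla_xU|\le CgU^{1/2},\qquad\int\omega\le C.
\end{equation}
Since $\bg\cdot\nabla c=\di(G\bxi)-\di_x(G\bxi)$, we have
\begin{equation}\label{Lambda}
E=\mathcal F_\eps(c)+\int\Lambda,\qquad\Lambda:=\tfrac1\eps(F-f)+\di_x(G\bxi).
\end{equation}
For a comparison velocity $\tu$ define, with $\mathcal A$ from \eqref{energy},
\[
\cE[\tu]:=\mathcal A+\int\Lambda-\int\bv\cdot\tu+\tfrac12\|\tu\|^2.
\]
This equals $\frac12\|\bv-\tu\|^2+E$ plus the nonnegative defect in \eqref{energy}. The defect is included so that $\cE[\bu]$ is continuous in time.

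The position of the phases is measured by $\psi:=\sigma^{-1}\int_{-1}^cg_0\dd c'\in[0,1]$ and $\beta:=\chi-\psi$. Since $g\in\mathcal C$,
\begin{equation}\label{Gpsi}
|G-i\Sigma|+|\nabla_x(G-i\Sigma)|\le C|\psi-i|\qquad\text{for }i\in\{0,1\}.
\end{equation}
The estimates are carried out under the following hypothesis, which is removed in Section~\ref{sec:final}.

\begin{assumption}\label{boot}
Let $\lambda(t)=K\eps^{1/2}\exp(Lt)$ with $K,L\ge1$, and let $\eps$ be so small that $L\lambda\le\min(\delta,\eps^{1/4})$ on $[0,T_0]$. Let $T_\eps\in(0,T_0]$ be such that
\[
\cE[\bu]\le\kappa\lambda^2\quad\text{and}\quad\|\beta\|_{L^1(\Omega)}\le\kappa\qquad\text{on }[0,T_\eps].
\]
\end{assumption}

The small number $\kappa\in(0,1)$ is fixed in the next two lemmas. All constants $C$ are independent of $\kappa,K,L,\eps$ and $T_\eps$.

Let $\zeta\in C_c^\infty((-2\delta,2\delta);[0,1])$ be equal to $1$ on $[-\delta,\delta]$. On $\Gamma_0$ define the excess on a normal segment and the height of the diffuse interface by
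\[
\hat e:=\overline{e+|\beta|1_{\{|r|>\delta\}}},\qquad h_0:=\overline{\zeta(r)\beta}.
\]

\begin{lem}\label{coerc}
Under Assumption~\ref{boot} we have
\begin{gather}
\|\hat e\|_{L^1(\Gamma_0)}\le CE,\qquad\|\beta\|_{L^1(\Omega)}\le CE^{1/2},\qquad\overline\omega\le C(1+\hat e),\label{c1}\\
|h_0|+|\nabla_sh_0|\le C(\hat e^{1/2}+\hat e),\qquad\int_{-\delta}^\delta|\psi-1_{\{r>h_0\}}|\dd r\le C(\eps+\hat e),\label{c2}\\
\int\omega|\bw|^2\le C\|\nabla\bw\|^2\qquad\text{for all }\bw\in H^1_0(\Omega)^d.\label{c3}
\end{gather}
\end{lem}

\begin{proof}
We have $\nabla\psi=\frac{g_0}{\sigma\eps}(\bZ+\bg)$ and $\psi(1-\psi)\le C\eps\omega$. Hence, for $|r|<2\delta$,
\begin{equation}\label{psibounds}
\partial_r\psi\ge C^{-1}\omega-Ce,\qquad|\mathbf P\nabla\psi|+|r||\nabla\psi|\le C(\omega e)^{1/2}.
\end{equation}
Integrating the first inequality in $r$ gives the bound for $\overline\omega$. It follows that $\overline{(\omega e)^{1/2}}\le C(\hat e^{1/2}+\hat e)$.

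On each of the two components $O$ of $\{|r|>\delta\}$ we have $|\nabla\psi|+\psi(1-\psi)\le Ce$. By Poincar\'e's inequality the mean value $\psi_O$ satisfies $\|\psi-\psi_O\|_{L^1(O)}+\psi_O(1-\psi_O)\le CE$. For small $\kappa$ we also know $|\psi_O-\chi|\le\frac12$ on $O$. Thus $\|\beta\|_{L^1(O)}\le CE$, which bounds $\hat e$.

Integration by parts gives
\[
\int_0^\delta\beta\dd r-\int_\delta^{2\delta}\beta\dd r=\int_0^{2\delta}\min(r,2\delta-r)\,\partial_r\psi\dd r,
\]
and similarly for $r<0$. Since $\beta$ has a sign on each side, $\overline{|\beta|}\le C(\hat e^{1/2}+\hat e)$. As $\overline{|\beta|}$ is bounded, even $\overline{|\beta|}\le C\hat e^{1/2}$. This completes \eqref{c1} and bounds $h_0$. The bound for $\nabla_sh_0$ follows from \eqref{psibounds}, because only tangential derivatives of $\psi$ occur.

Let $h_1=\int_{-\delta}^\delta\beta\dd r\in[-\delta,\delta]$. Then $|h_1-h_0|\le\hat e$ and
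\[
\int_{-\delta}^\delta|\psi-1_{\{r>h_1\}}|\dd r=2\int_{-\delta}^{h_1}\psi\dd r=2\int_{h_1}^\delta(1-\psi)\dd r.
\]
If $\psi\le\frac23$ on $(-\delta,h_1)$ or $\psi\ge\frac13$ on $(h_1,\delta)$, this is at most $6\,\overline{\psi(1-\psi)}\le C\eps(1+\hat e)$. Otherwise $\psi$ decreases by at least $\frac13$ between two points of the segment, and \eqref{psibounds} implies $\hat e\ge C^{-1}$. In both cases \eqref{c2} follows.

The segments with $\hat e\le1$ contribute at most $C\|\bw^*\|_{L^2(\Gamma_0)}^2$ to \eqref{c3}. On the rest $\Omega'$ of $\Omega$ we have $\int_{\Omega'}\omega\le CE$ and $\omega\le C/\eps$. Therefore
\[
\int_{\Omega'}\omega|\bw|^2\le\|\omega\|_{L^{3/2}(\Omega')}\|\bw\|_{L^6}^2\le C(\eps^{-1/2}E)^{2/3}\|\nabla\bw\|^2,
\]
and $E\le\lambda^2\le\eps^{1/2}$.
\end{proof}

\subsection{The Corrector of the Velocity}

By \eqref{L2}, $[\nabla\bu]=-\nabla_\Gamma\Sigma\otimes\bn$. Adding the following field to $\bu$ moves this jump to the diffuse interface.

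\begin{lem}\label{corr}
Let Assumption~\ref{boot} hold. There are functions $a$ and $\tilde h$ of $(s,t)$ and a divergence free field $\bW\in L^\infty(0,T_\eps;W^1_\infty)\cap H^1(0,T_\eps;L^2)$, supported in $\{|r|<\delta\}$, such that with $\tilde\chi:=1_{\{r>\tilde h\}}$ and $\bw:=\bv-\bu-\bW$
\begin{gather}
0\le a\le1,\qquad\|a\|^2_{L^2(\Gamma_0)}+\int_{\{|r|<2\delta\}}\omega a^2\le CE,\label{W1}\\
|\tilde h|+|\nabla_s\tilde h|\le Ca,\qquad\int_{\{|r|<\delta\}}|\psi-\tilde\chi|\le C\lambda^2,\label{W2}\\
|\bW|+\big|\nabla\bW+(\tilde\chi-\chi)\,\eta\nabla\Sigma\otimes\bn\big|\le Ca,\label{W3}\\
\|D_t\bW\|\le C\big(\lambda+\|\nabla\bw\|+\eps\mathcal D^{1/2}\big).\label{W4}
\end{gather}
\end{lem}

\begin{proof}
\emph{Step 1: Smoothing.} Let $A_\ell$ denote the average over geodesic balls of radius $\ell$ in $\Gamma_0$, and put
\[
a:=\sup_{\lambda\le\ell\le3\delta}A_\ell(\hat e^{1/2}+\hat e).
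\]
For these $\ell$ we have $A_\ell\hat e\le CE\lambda^{1-d}\le C\kappa$, because $d\le3$. Hence $a\le C\kappa^{1/2}\le1$ for small $\kappa$. With the Hardy--Littlewood maximal operator $\mathcal M$ we get $a\le\mathcal M\hat e^{1/2}+\min(\mathcal M\hat e,1)$. The $L^2$ bound for the first term and the weak $L^1$ bound for the second give $\|a\|_{L^2}^2\le CE$. With \eqref{c1} this proves \eqref{W1}.

Let $K_\ell(s,s')\ge0$ be a fixed bump function of $\operatorname{dist}(s,s')^2/\ell^2$, supported in $\operatorname{dist}(s,s')\le\ell$ and normalized to have integral one in $s'$. Its $i$-th derivatives in $(\ell,s,s')$ are $O(\ell^{1-d-i})$. For $|y|\le2\delta$ set
\[
\ell:=(\lambda(t)^2+y^2)^{1/2},\qquad h(y,s,t):=\int_{\Gamma_0}K_\ell(s,s')h_0(s',t)\dd s',\qquad\tilde h:=h|_{y=0}.
\]
Derivatives of $K_\ell$ in $(\ell,s)$ have integral zero. So Poincar\'e's inequality and \eqref{c2} give
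\begin{equation}\label{hb}
|h|+|\nabla_{y,s}h|+\ell|\nabla^2_{y,s}h|\le Ca.
\end{equation}
Moreover $\|\tilde h-h_0\|_{L^1}\le C\lambda\|\nabla_sh_0\|_{L^1}\le C\lambda^2$. Since $\eps+E\le2\lambda^2$, \eqref{W2} follows from \eqref{c2}.

\emph{Step 2: Time derivatives.} Let $\tilde a:=|\partial_th|+\ell|\nabla_{y,s}\partial_th|$. We claim that, uniformly in $y$,
\begin{equation}\label{ht}
\|\tilde a\|_{L^2(\Gamma_0)}\le C\big(\lambda+\|\nabla\bw\|+\eps\mathcal D^{1/2}\big).
\end{equation}
The dependence of $\ell$ on $t$ contributes $O(a)$ to $\tilde a$, since $\lambda'\le1$. Now fix $\ell$ and $s$, and let $(r,s')$ be the coordinates of $x$. Define $\varphi(x,t)$ by $\varphi\dd x=\zeta(r)K_\ell(s,s')\dd r\dd s'$. Then $h$ equals $-\int\psi\varphi$ up to a constant. The function $\varphi$ solves the continuity equation with the velocity $\bu^\sharp$ of the moving coordinates, and $|\bu^\sharp-\bu|\le C|r|$. By \eqref{chain},
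\[
\frac{\mathrm d}{\mathrm dt}\int\psi\varphi=\int\varphi\,(\bu^\sharp-\bv)\cdot\nabla\psi-m_\eps\nabla\mu\cdot\nabla(\psi'\varphi).
\]
We have $|\nabla\psi|\le C\omega^{1/2}(\omega+e)^{1/2}$. As $\ell\ge\eps$, also $|\nabla\psi'|+\psi'/\ell\le C\eps^{-1/2}(\omega+e)^{1/2}$. The same computation applies to $\ell\nabla_{\ell,s}K_\ell$ in place of $K_\ell$. Using the Cauchy--Schwarz inequality, $A_\ell\overline{\omega+e}\le C$ and $m_\eps\le C\eps^3$, we find
\[
\tilde a^2\le Ca^2+CA_\ell\Big(\,\overline{r^2\omega+|\bv-\bu|^2\omega+\eps^2m_\eps|\nabla\mu|^2}\,\Big).
\]
Integrate over $\Gamma_0$ and write $\bv-\bu=\bw+\bW$. Then \eqref{ht} follows from \eqref{c3}, \eqref{W1} and the bound $|\bW|\le Ca$, which is obtained below from \eqref{hb} alone.

\emph{Step 3: Definition of $\bW$.} Fix $\kappa$ so small that $|h|\le\delta/2$ and $|\partial_yh|\le\frac12$. As for the regularized distance of \cite{Li}, define $\phi(x,t)$ on $\{|r|\le\delta\}$ by
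\[
\phi+h(\phi,s,t)=r.
\]
Then $\{\phi>0\}=\{r>\tilde h\}$. Evaluate $\ell$ and $\tilde a$ at $y=\phi$, so that $|\phi|\le\ell$. Implicit differentiation gives
\[
|\phi-r|+|\nabla(\phi-r)|+\ell|\nabla^2(\phi-r)|\le Ca,\qquad|\partial_t(\phi-r)|+\ell|\nabla\partial_t(\phi-r)|\le C(a+\tilde a).
\]
Let $\Psi:=\frac12(\phi_+^2-r_+^2)$, so that $\nabla\Psi=\phi_+\nabla\phi-r_+\bn$. Then $|\Psi|+|\nabla\Psi|\le Ca$, $|D_t\Psi|\le C(a+\tilde a)$, and
\[
\nabla^2\Psi=(\tilde\chi-\chi)\,\bn\otimes\bn+O(a),\qquad D_t\nabla\Psi=(\tilde\chi-\chi)(D_tr)\bn+O(a+\tilde a).
\]
Where $\tilde\chi\ne\chi$ we have $|D_tr|\le C|r|\le Ca$. With $\mathbf b:=-\eta\nabla\Sigma$ put
\[
W_i:=\sum_j\partial_j\big((b_in_j-n_ib_j)\Psi\big).
\]
This field is divergence free by antisymmetry. Since $\mathbf b\cdot\bn=0$, we obtain \eqref{W3}. Finally $|D_t\bW|\le C(a+\tilde a)$, and \eqref{W4} follows from \eqref{ht} after the change of variables $r\mapsto\phi$.
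\end{proof}

\section{Estimates for the Remainder Terms}\label{sec:rem}

Let Assumption~\ref{boot} hold. Put $\tu=\bu+\bW$ and $\bw=\bv-\tu$. By \eqref{W3}, $\|\nabla\tu\|_{L^\infty}\le C$.

\subsection{The Structure of the Remainder}

The chemical potential belonging to $E$ is $\nu:=\mu+\Lambda'$, where $\Lambda'=-M/\eps+\di_x\bg$. Computing $\di\bZ$ gives
\begin{equation}\label{nu}
\nu=-\di\bZ+\tfrac1\eps\big(U'-g'\bxi\cdot\bZ\big).
\end{equation}
Note that $\bZ$ is tangential on $\partial\Omega$.

\begin{lem}\label{ident}
For almost all $t\in(0,T_\eps)$ we have $\frac{\mathrm d}{\mathrm dt}\cE[\tu]+\|\nabla\bw\|^2=R_1+R_2+R_3+R_4$, where
\begin{align*}
R_1&=-\int\bw\cdot\big(D_t\bW+(\bw+\bW)\cdot\nabla\tu\big)+\frac1\eps\int D_tU-\bZ\cdot(\nabla\tu)^T\bZ,\\
R_2&=\frac1\eps\int(\bw+\bW)\cdot\nabla_xU-\bZ\cdot\big((\bw+\bW)\cdot\nabla_x\big)\bg-\bZ\cdot(\nabla\bW)^T\bg,\\
R_3&=-\int\nabla\bw:\big(\nabla_x(G\bxi)^T-\chi\nabla(\Sigma\bxi)^T+\nabla\bW\big),\\
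R_4&=-\frac1\eps\int\bZ\cdot\big(D_t\bg+(\nabla\bu)^T\bg\big)-m_\eps\int\nabla\mu\cdot\nabla\nu.
\end{align*}
\end{lem}

\begin{proof}
Test \eqref{H1} with $\tu$ and \eqref{L1} with $\bw$, and apply \eqref{chain} to $\Lambda$. With $\bT=\Sigma H\bn+\nabla_\Gamma\Sigma$ this yields
\begin{align*}
\frac{\mathrm d}{\mathrm dt}\cE[\tu]+\|\nabla\bw\|^2={}&-\int\bw\cdot\big(D_t\bW+(\bw+\bW)\cdot\nabla\tu\big)-\int\nabla\bW:\nabla\bw-\int_{\Gamma_t}\bT\cdot\bw\\
&+\int(\partial_t+\bv\cdot\nabla_x)\Lambda-\eps\int\nabla c\otimes\nabla c:\nabla\tu-m_\eps\int\nabla\mu\cdot\nabla\nu.
\end{align*}
For $\partial\in\{\partial_t,\partial_{x_1},\dots,\partial_{x_d}\}$, taken at fixed $c$, we have $\partial F=\partial U+\bg\cdot\partial\bg$ and hence
\[
\partial\Lambda=\tfrac1\eps(\partial U-\bZ\cdot\partial\bg)+\di\big(\partial(G\bxi)\big).
\]
Consequently
\[
\int(\partial_t+\bv\cdot\nabla_x)\Lambda=\frac1\eps\int\Big((\partial_t+\bv\cdot\nabla_x)U-\bZ\cdot(\partial_t+\bv\cdot\nabla_x)\bg\Big)-\int\nabla\bv:\nabla_x(G\bxi)^T.
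\]
In the last integral we split $\bv=\tu+\bw$. Since $\di\tu=0$, we have $\int\nabla\tu:\nabla(G\bxi)^T=0$. Therefore
\[
-\int\nabla\tu:\big(\nabla_x(G\bxi)^T+\eps\nabla c\otimes\nabla c\big)=-\int\nabla c\cdot(\nabla\tu)\bZ=-\frac1\eps\int\bZ\cdot(\nabla\tu)^T(\bZ+\bg).
\]
Finally, two integrations by parts in $\Omega^+(t)$, whose outer normal is $-\bn$, give
\[
-\int\chi\,\nabla\bw:\nabla(\Sigma\bxi)^T=\int_{\Gamma_t}\bw\cdot\nabla\Sigma-(\bw\cdot\bn)\di(\Sigma\bxi)=\int_{\Gamma_t}\bT\cdot\bw.
\]
Collecting these identities proves the lemma.
\end{proof}

\subsection{Estimating the Remainder}

\begin{lem}\label{R123}
$|R_1|+|R_2|+|R_3|\le C\lambda\big(\lambda+\|\nabla\bw\|+\eps\mathcal D^{1/2}\big)$.
\end{lem}

\begin{proof}
We have $\|\bw\|+\|\bW\|\le C\lambda$. So the bound for $R_1$ follows from \eqref{W4} and \eqref{Ubounds}.

Since $\nabla\Sigma\cdot\bxi=0$, \eqref{W3} gives $|(\nabla\bW)^T\bg|\le Cga$. Using \eqref{Ubounds}, \eqref{c3} and \eqref{W1}, we obtain
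\[
|R_2|\le CE^{1/2}\Big(\int\omega|\bw|^2+\int_{\{|r|<\delta\}}\omega a^2\Big)^{1/2}\le C\lambda(\|\nabla\bw\|+\lambda).
\]

The integrand of $R_3$ is supported in $\{|r|<\delta\}$. There
\[
\nabla(\Sigma\bxi)^T=\eta\nabla\Sigma\otimes\bn+\Sigma\eta'\,\bn\otimes\bn+\mathbf S,\qquad\mathbf S:=\Sigma\eta\nabla\bn,
\]
and $|\eta'|\le C|r|\le Ca$ where $\tilde\chi\ne\chi$. By \eqref{Gpsi} and \eqref{W3},
\[
\nabla_x(G\bxi)^T-\chi\nabla(\Sigma\bxi)^T+\nabla\bW=(\tilde\chi-\chi)\mathbf S+O(|\psi-\tilde\chi|+a).
\]
The error term has $L^2$-norm at most $C\lambda$, by \eqref{W1} and \eqref{W2}. In the remaining term we integrate by parts over the region between $\Gamma_t$ and the graph of $\tilde h$. This region has thickness $O(a)$, the normals of its two boundaries are $\pm\bn+O(a)$, and $\mathbf S\bn=0$. Hence
\[
\Big|\int(\tilde\chi-\chi)\,\mathbf S:\nabla\bw\Big|\le C\int_{\Gamma_0}a\,\bw^*\le C\lambda\|\nabla\bw\|.\qedhere
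\]
\end{proof}

Both parts of $R_4$ contain a term which is linear in $\bZ$. The profile equation makes these terms cancel.

\begin{lem}\label{R4}
$R_4\le C\lambda^2$.
\end{lem}

\begin{proof}
Put $\cR:=|\bZ|+U^{1/2}+\eps g$. Then $\eps^{-1}\|\cR\|^2\le C(E+\eps^2)\le C\lambda^2$.

\emph{Step 1: Cancellation.} Test \eqref{nu} with $N$, and use $\nabla N=\frac1\eps N'(\bZ+\bg)+\nabla_xN$ and $|NU'|\le CU$. This gives
\[
\int\nu N=\frac1\eps\int(gN'-g'N)\,\bxi\cdot\bZ+O(\eps^{-1}\|\cR\|^2).
\]
By \eqref{geq} and $g|r|\le CU^{1/2}$ we conclude that
\begin{equation}\label{cancel}
R_4\le-m_\eps\int\nabla\mu\cdot\nabla\nu-m_0\int\nu N+C\lambda^2.
\end{equation}

\emph{Step 2: The dissipation.} Lemma~\ref{glem} and $\eps\nabla c=\bZ+\bg$ imply
\[
\nabla\mu=\nabla\nu+\eps^{-2}gM'\bxi+O(\eps^{-2}\cR),\qquad\eps\di(gM'\bxi)=N+O(\cR1_{\{|c|<1\}}).
\]
Insert the first identity into \eqref{cancel}, integrate the middle term by parts, and use the second identity. Since $m_\eps=m_0\eps^3$, the terms $m_0\int\nu N$ cancel. Young's inequality leaves
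\begin{equation}\label{step2}
R_4\le-\frac{m_\eps}2\|\nabla\nu\|^2+m_0\eps\int_{\{|c|<1\}}\nu^2+C\lambda^2.
\end{equation}

\emph{Step 3: Interpolation.} Let $\gamma(c)=\min(1,(2-c)_+)$ and test \eqref{nu} with $\gamma(c)\nu_+$. Where $\gamma'\ne0$ we have $\bZ=\eps\nabla c$, so $\nu_+\bZ\cdot\nabla\gamma(c)\le0$. Moreover $U'\le0$ for $c\le-1$, and $|U'|\le CU^{1/2}$ for $|c|\le2$. Hence
\[
\int\gamma\nu_+^2\le\|\bZ\|\|\nabla\nu\|+\frac C\eps\int\gamma\nu_+\cR.
\]
We absorb the last term and argue in the same way with $\gamma(-c)\min(\nu,0)$. This yields
\[
m_0\eps\int_{\{|c|<1\}}\nu^2\le Cm_0\big(\eps\|\cR\|\|\nabla\nu\|+\eps^{-1}\|\cR\|^2\big)\le\frac{m_\eps}2\|\nabla\nu\|^2+C\lambda^2.
\]
Together with \eqref{step2} this proves the lemma.
\end{proof}

\subsection{Proofs of the Convergence Results}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{main}]
First let $m_\eps=m_0\eps^3$. At $t=0$ we have $g=g_0$ and $F=f$. So \eqref{Lambda} gives
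\[
E(0)=\mathcal F_\eps(c_0^\eps)-\sigma\mathcal H^{d-1}(\Gamma_0)-\sigma\int\beta\di\bxi,
\]
and \eqref{data} implies $\cE[\bu](0)+\|\beta(0)\|_{L^1}\le C\eps$.

Suppose Assumption~\ref{boot} holds. Since $\|\bW\|^2\le CE$, we have $\cE[\tu]\simeq\cE[\bu]$. Lemmas~\ref{ident}--\ref{R4} give $\frac{\mathrm d}{\mathrm dt}\cE[\tu]\le C(\lambda^2+\eps^2\mathcal D)$, and $\int_0^{T_0}\mathcal D\dd t\le C$ by \eqref{energy}. Hence
\[
\cE[\bu](t)\le C_1\big(\eps+L^{-1}\lambda(t)^2\big),\qquad\|\beta(t)\|_{L^1}\le C_1\lambda(t)\qquad\text{on }[0,T_\eps],
\]
with $C_1\ge1$ independent of $K$ and $L$. Choose $K^2=L=4C_1/\kappa$ and then $\eps$ small. The two inequalities in Assumption~\ref{boot} then hold at $t=0$, and on any admissible interval $[0,T_\eps]$, with $\kappa/2$ in place of $\kappa$. Both quantities are continuous in time, so we may take $T_\eps=T_0$. Thus
\begin{equation}\label{final}
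\|\bv-\bu\|^2+E+\|\beta\|_{L^1}^2\le C\eps\qquad\text{on }[0,T_0].
\end{equation}
Since $|c-(2\chi-1)|\le C(|\beta|+f(c)^{1/2})$ and $\int f(c)\le C\eps$, this proves \eqref{conv1}.

Next, $\|\bZ\|\|\nabla c\|\le C\eps^{1/2}$. By \eqref{Gpsi} and \eqref{final}, the following equalities therefore hold up to errors $O(\eps^{1/2}\|\varphi\|_{C^1})$:
\[
\int\eps\nabla c\otimes\nabla c:\varphi\approx\int\bg\otimes\nabla c:\varphi=-\int\di_x(G\varphi^T\bxi)\approx-\int\chi\di(\Sigma\varphi^T\bxi)=\int_{\Gamma_t}\Sigma\,\bn\otimes\bn:\varphi.
\]
This is \eqref{conv2}.

In general put $m_1=m_\eps/\eps^3>0$. For small $\eps$, Theorem~\ref{wp} provides a regular solution with parameter $m_1$ on $[0,T_0]$. The quantities on which our constants depend are uniform for $m_1$ near $m_0$; in particular no positive lower bound for $m_1$ was used. So the above estimates hold for this solution. Its Lagrangian quantities $\bV$, $X$, $J$, $\bn\circ X$ and $\Sigma\circ X$ differ uniformly by $O(|m_1-m_0|)$ from those for $m_0$. As $\bu$ is Lipschitz, the triangle inequality completes the proof.
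\end{proof}

\begin{proof}[Proof of Theorem~\ref{AC}]
Lemma~\ref{profile} holds with the heat kernel in place of the biharmonic one, and the proof of Theorem~\ref{wp} uses nothing else about \eqref{L3}. By the maximum principle $|\theta|\le1$. The function $\partial_\rho\theta$ solves a linear second order equation with bounded coefficients. Since $|\theta_0'''|\le C\theta_0'$, comparison gives $\partial_\rho\theta\ge\exp(-Ct)\theta_0'$, which is \eqref{mono}.

For the convergence let $m_\eps=m_0\eps^2$ and $N:=-M$. Again $\partial_t\theta=m_0N$, so Lemma~\ref{glem} is unchanged. The last term in \eqref{chain} becomes $-m_0\eps\mu k'$, and it enters at two places. In Step~2 of the proof of Lemma~\ref{corr} we use
\[
m_0\eps|\mu|\psi'\le C\eps\,(m_\eps/\eps)^{1/2}|\mu|\,\omega^{1/2},
\]
which again leads to \eqref{ht}. In \eqref{cancel} the first term on the right is replaced by
\[
-m_0\eps\int\mu\nu=-m_0\eps\|\nu\|^2+m_0\int\nu N+m_0\eps\int\nu\di_x\bg\le m_0\int\nu N+C\eps^2.
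\]
So $R_4\le C\lambda^2$, and the proof of Theorem~\ref{main} applies.
\end{proof}

\end{document}
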